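\documentclass[english]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\su}{\subseteq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{The structure of long zero-sum free sequences in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sequence in a finite abelian group is zero-sum free if none of its non-empty subsequences sums to zero. For fixed $r$ and large $n$, the longest zero-sum free sequences in $(\Z/n\Z)^r$ have about $rn$ terms. The inverse Davenport problem asks what these sequences look like, and for general $n$ it has been solved only for $r\leq 2$. We prove a structure theorem in every rank. If a zero-sum free sequence has $rn-\Delta$ terms, then in suitable coordinates it has, for each $j$, at least $n-O_r(\Delta+1)$ terms whose last non-zero coordinate is a $1$ in position $j$. This holds for all $n$ and $\Delta$, and the error term has the optimal order. In particular, Property~B extends to every rank up to an additive constant. The main new ingredient is a rigidity theorem for lattice points in zonotopes, which we prove using mixed Hodge theory.
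\end{abstract}

\section{Introduction}

Let $G$ be a finite abelian group. A sequence of elements of $G$ is \emph{zero-sum free} if no non-empty subsequence sums to zero. The Davenport constant $\D(G)$ is the least $\ell$ such that no sequence of length $\ell$ is zero-sum free. The Erd\H{o}s-Ginzburg-Ziv constant $\s(G)$ is the least $\ell$ such that every sequence of length $\ell$ has a zero-sum subsequence of length $\exp(G)$. We write $\Z_n=\Z/n\Z$ and consider the groups $G=\Z_n^r$.

A \emph{coordinate system} is an isomorphism $(x_1,\dots,x_r)\colon G\to\Z_n^r$. Its $j$-th \emph{level} is the set
$$\{g\in G\mid x_j(g)=1,\ x_{j+1}(g)=\dots=x_r(g)=0\}.$$
A sequence consisting of $n-1$ arbitrary terms from each level is zero-sum free, as one sees by looking at the highest level that a subsequence uses. Hence $\D(\Z_n^r)\geq r(n-1)+1$.

Erd\H{o}s, Ginzburg and Ziv \cite{egz} proved $\s(\Z_n)=2n-1$, and Alon and Dubiner \cite{alondub} proved
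\begin{equation}\label{eq-ad}
\s(\Z_n^r)\leq c_rn
\end{equation}
with $c_r$ depending only on $r$. See \cite{foxsau,sauzak,zak} for later upper bounds. Olson \cite{olson} showed that $\D(\Z_n^r)=r(n-1)+1$ if $n$ is a prime power. Girard \cite{girard} combined this with (\ref{eq-ad}) to obtain
\begin{equation}\label{eq-girard}
\D(\Z_n^r)=(r+o(1))n\qquad\text{for fixed $r$ and $n\to\infty$.}
\end{equation}
Recently, Gao, Geroldinger, Wang and Zeng \cite{ggwz} proved $\D(\Z_n^r)=r(n-1)+1$ for all $n$ that are large in terms of $r$. They also showed that this formula fails in large rank whenever $n$ is not a prime power.

Much less is known about the structure of long zero-sum free sequences. For $r=1$ it is understood for all lengths above $n/2$, by work of Bovey, Erd\H{o}s and Niven \cite{ben}, Savchev and Chen \cite{savchen}, and Yuan \cite{yuan}. For $r=2$, the sequences of maximum length $2n-2$ are described by Property~B, which says that some element occurs at least $n-2$ times. This was proved for primes by Reiher \cite{reiher}, and the general case was reduced to primes by Gao, Geroldinger and Grynkiewicz \cite{ggg}. In higher rank there are results for special families of groups with a small invariant factor (see for example \cite{girsch}). To our knowledge, no structure theorem was known for $\Z_n^r$ with $r\geq 3$ and $n$ large, even for prime $n$ and maximum length. We show that every long zero-sum free sequence is close to the example above.

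\begin{theo}\label{thm1}
For every $r\geq 1$ there is a constant $C=C(r)$ with the following property. Let $n\geq 2$ and $\Delta\geq 0$ be integers, and let $S$ be a zero-sum free sequence in $\Z_n^r$ with at least $rn-\Delta$ terms. Then there is a coordinate system in which each of the $r$ levels contains at least $n-C(\Delta+1)$ terms of $S$.
\end{theo}

The first level is a single element, so we obtain a version of Property~B for every rank and every length.

\begin{coro}\label{coro2}
Under the assumptions of Theorem \ref{thm1}, some element of order $n$ occurs in $S$ at least $n-C(\Delta+1)$ times.
\end{coro}

The error term is optimal up to the value of $C$, since a sequence with $rn-\Delta$ terms has a level with at most $n-\Delta/r$ terms. Some error is needed even at length $r(n-1)$. For example, for $n\geq 4$ take $n-2$ copies of each standard basis vector of $\Z_n^3$, together with $(1,0,1)$, $(1,1,1)$ and $(0,1,-1)$. Every non-empty subsum of the last three vectors has a coordinate equal to $1$, so the sequence is zero-sum free, but no element occurs $n-1$ times. Our proof uses compactness and gives no explicit value of $C$.

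Theorem \ref{thm1} also yields a description of the elements that a nearly extremal sequence fails to represent. Say that a function $f$ on $G$ has \emph{degree at most $d$} if it is annihilated by every product of $d+1$ operators of the form $\partial_gf(y)=f(y+g)-f(y)$.

\begin{theo}\label{thm3}
Let $r\geq 1$ and $d\geq 0$, let $n$ be sufficiently large in terms of $r$ and $d$, and let $S$ be a zero-sum free sequence in $\Z_n^r$ with $r(n-1)-d$ terms. Then there are a prime $p\mid n$ and a function $f\colon\Z_n^r\to\F_p$ of degree at most $d$ such that $f(0)\neq 0$ and $f$ vanishes at every non-zero element that is not a subsum of $S$.
\end{theo}

For $d=1$ the missing elements thus lie in a non-trivial coset of a proper subgroup. This confirms, for these groups, Gao's conjecture on the invariant $\nu(G)$ (see \cite{gao,gaogerold}). The same argument recovers the formula for $\D(\Z_n^r)$ from \cite{ggwz}, which we do not use.

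We deduce Theorem \ref{thm1} from a continuous analogue. A \emph{weighting} of $\Q^r$ is a finitely supported function $\alpha\colon\Q^r\to[0,\infty)$, and $|\alpha|$ is its total weight. A \emph{zero-sum} of $\alpha$ is a non-empty set $B$ with real numbers $0<t(v)<\alpha(v)$ for $v\in B$, such that $\sum_{v\in B}t(v)v$ lies in the group $\langle B\rangle$ generated by $B$. If there is none, then $\alpha$ is \emph{zero-sum free}. The levels of a list of $r$ linear forms on $\Q^r$ are defined as above.

\begin{theo}\label{thm4}
A weighting of $\Q^r$ of total weight $r$ is zero-sum free if and only if there are linear coordinates in which every level has weight $1$.
\end{theo}

In Section \ref{sect2} we prove Theorem \ref{thm4}, together with stable versions of it and a covering lemma. In Section \ref{sect3} we deduce Theorem \ref{thm1}, and in Section \ref{sect4} we prove Theorem \ref{thm3}.

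Several ideas come from earlier work. Translating zero-sums into lattice points, with the lattice generated by the vectors actually used, is due to Zakharov \cite{zak}; see also Pohoata and Zakharov \cite{pohzak}. Lemma \ref{lem-quotient} combines the greedy growth of subset sums used by Alon and Dubiner \cite{alondub} with Bogolyubov's argument. Our use of logarithmic forms of top weight is related to \cite{brodup,lamspeyer}.

\section{Proof of Theorem \ref{thm4}}\label{sect2}

We write $\alpha(B)$ for the weight of a set $B$.

\begin{lem}\label{lem-modp}
Let $\alpha$ be a zero-sum free weighting with support $V$ contained in a lattice $\Lambda$. For every large prime $p$, the sequence in $\Lambda/p\Lambda$ with $\lceil\alpha(v)p\rceil-1$ copies of each $v\in V$ is zero-sum free. Moreover,
\begin{equation}\label{eq-rank}
\alpha(B)\leq\rk B\qquad\text{for all }B\su V.
\end{equation}
\end{lem}

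\begin{proof}
For large $p$, none of the groups $\Lambda/\langle B\rangle$ with $B\su V$ has $p$-torsion. So a zero-sum subsequence with $c(v)$ copies of $v$ would give the zero-sum $t=c/p$ of $\alpha$. For (\ref{eq-rank}), apply this to the restriction of $\alpha$ to $B$ with $\Lambda=\langle B\rangle$, use Olson's theorem, and let $p\to\infty$.
\end{proof}

We next recall some Hodge theory. Let $Y$ be a smooth quasi-projective complex variety of pure dimension $r$, and let $\omega$ be a regular $r$-form on $Y$. For the valuation $\nu$ of a prime divisor on a smooth birational model of $Y$, put $a_\nu(\omega)=\operatorname{ord}_\nu(\omega)+1$. Under pullback to a finite cover, this number is multiplied by the ramification index. We call $\omega$ a \emph{log form} if $a_\nu(\omega)\geq 0$ for all $\nu$.

By Deligne's theory \cite{deligne} (see also \cite[Chapters 3 and 4]{petste}), the log forms map isomorphically onto $F^rH^r(Y,\C)=\bigoplus_qI^{r,q}$. Here $I^{p,q}$ is the Deligne splitting, which is preserved by all morphisms of mixed Hodge structures. Let $\omega^\sharp$ be the log form corresponding to the $I^{r,r}$-component of $\omega$. We use three standard facts, in which $D$ is a smooth divisor in a smooth variety $Y'$ and $Y=Y'\setminus D$.
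\begin{itemize}
\item[(H1)] Restriction to open sets, pullback by finite \'etale maps, and the residue along $D$ take log forms to log forms and commute with $\omega\mapsto\omega^\sharp$. (The residue $H^r(Y)\to H^{r-1}(D)(-1)$ is a morphism of mixed Hodge structures.)
\item[(H2)] If $r=0$, then $\omega^\sharp=\omega$. If $r\geq 1$ and $a_\nu(\omega)>0$ for all $\nu$, then $\omega^\sharp=0$. (Such a form extends to a smooth compactification, so it lies in $I^{r,0}$.)
\item[(H3)] If $Y'$ is affine, then every log form on $D$ is the residue of a log form on $Y$. (The residue map is surjective in cohomology, since the next term in the Gysin sequence is $H^{r+1}(Y')=0$.)
\end{itemize}

Now let $\alpha$ be a weighting with rational values that satisfies (\ref{eq-rank}) and whose support $V$ generates $\Z^r$. Consider the zonotope $Z=\sum_{v\in V}[0,\alpha(v)]v$. An integer point in the interior of $Z$ gives a zero-sum of $\alpha$ with $B=V$.

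Let $b\in\Q^r$, and let $N$ be a common denominator of $b$ and $\alpha$. Let $U$ be the set of $z\in(\C^*)^r$ with $z^v\neq 1$ for all $v\in V$. We define a finite \'etale cover $Y$ of $U$ and a form $\omega$ on $Y$ by
$$\rho^N=z^{Nb}\prod_{v\in V}(1-z^v)^{N\alpha(v)},\qquad \omega=\frac{\omega_0}{\rho},\qquad\text{where }\ \omega_0=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}.$$
The forms $h\omega$ with $h$ regular on $U$ make up one eigenspace for the action of the $N$-th roots of unity on $\rho$.

\begin{lem}\label{lem-forms}
If $b=0$, then $\omega$ is a log form. For any $b$, if $h\omega$ is a log form, then $h$ is a Laurent polynomial with all exponents in $b+Z$.
\end{lem}

\begin{proof}
For linearly independent $I\su V$ put $\omega_I=\omega_0/\prod_{v\in I}(1-z^v)$. Since $d\log\frac{z^v}{1-z^v}=\frac{d\log z^v}{1-z^v}$, the form $\omega_I$ is a constant multiple of a product of logarithmic differentials. Hence it is a log form. By (\ref{eq-rank}) and Edmonds' description of the matroid polytope \cite{edmonds}, $\alpha$ is a convex combination $\sum_Ic_I1_I$ of such sets. For $b=0$ we get $a_\nu(\omega)=\sum_Ic_Ia_\nu(\omega_I)\geq 0$.

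Now let $h\omega$ be a log form. Along each component of a divisor $z^v=1$, the function $\rho^N$ vanishes and $\omega_0$ has order $0$, so $h$ cannot have a pole. Thus $h$ is a Laurent polynomial. A primitive linear form $\xi$ on $\Z^r$ defines a toric divisor, along which $z^\mu$ has order $\xi(\mu)$ and $\omega_0$ has a simple pole. If $\nu$ lies over this divisor with ramification index $e$, then
\begin{equation}\label{eq-toric}
a_\nu(h\omega)=e\cdot\Big(\min_{\mu\text{ exponent of }h}\xi(\mu)-\min_{b+Z}\xi\Big).
\end{equation}
This is non-negative for all $\xi$, so all exponents lie in $b+Z$.
\end{proof}

\begin{lem}\label{lem-top}
If $\alpha$ is zero-sum free and $b=0$, then $\omega^\sharp=\omega$.
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being (H2). Let $\xi$ be the primitive inner normal of a facet of $Z$, so that $V\cap\xi^\perp$ spans $\xi^\perp$. Consider the residue of $\omega$ along the divisors lying over the toric divisor of $\xi$.

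If $\xi(v)<0$ for some $v\in V$, then the residue is zero by (\ref{eq-toric}). Otherwise the factors $1-z^v$ with $\xi(v)>0$ restrict to $1$ on the toric divisor. The residue is then a constant multiple of the form attached to the restriction of $\alpha$ to $\xi^\perp$, pulled back along the finite \'etale map given by the inclusion $\langle V\cap\xi^\perp\rangle\su\Z^r\cap\xi^\perp$. This restriction of $\alpha$ is zero-sum free. So in both cases, by induction and (H1), the residue is fixed by $\sharp$.

By (H1), the log form $\omega-\omega^\sharp$ therefore has zero residue along all these divisors. Also by (H1), it lies in the same eigenspace as $\omega$, so it equals $h\omega$ for some $h$. By Lemma \ref{lem-forms} and (\ref{eq-toric}), all exponents of $h$ lie in the interior of $Z$. As $\alpha$ is zero-sum free, $h=0$.
\end{proof}

Suppose now that $|\alpha|=r\geq 1$. We will also take a residue at the point $z=(1,\dots,1)$. Its ideal is generated by the functions $g_v=1-z^v$ for $v\in V$. Adjoining all quotients $g_v/g_w$ to the coordinate ring of $(\C^*)^r$ gives an affine open subset $U'$ of the blow-up of this point.

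Fix $v_0\in V$, and let $\ell_v$ be the linear part of $g_v$. Then $U'\setminus U$ is the divisor $g_{v_0}=0$. It is the complement of the hyperplanes $\ell_v=0$ in the affine space $\ell_{v_0}=1$ of dimension $r-1$. Since $|\alpha|=r$, the substitution $\rho=g_{v_0}^r\rho'$ extends $Y$ to a finite \'etale cover $Y'$ of $U'$. The variety $Y'$ is smooth and affine, and $D=Y'\setminus Y$ is given by $\rho'^N=\prod_v\ell_v^{N\alpha(v)}$. As $\omega_0$ vanishes to order $r-1$ along the exceptional divisor, $\omega$ has a simple pole along $D$, with residue
$$\omega_D=\Omega/\rho'\neq 0,$$
where $\Omega$ is a translation-invariant volume form on the affine space. Neither $D$ nor $\omega_D$ depends on $b$. By Lemma \ref{lem-forms} with $b=0$, the form $\omega_D$ is a log form.

\begin{lem}\label{lem-rational}
Let $\alpha$ be a zero-sum free weighting of $\Q^r$ with rational values and $|\alpha|=r$. Then there are linear coordinates in which every level has weight $1$.
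\end{lem}

\begin{proof}
We first find a vector of weight $1$. For this we may restrict $\alpha$ to a minimal non-empty subset $V$ of its support with $\alpha(V)=\rk V$, and assume $\langle V\rangle=\Z^r$. We have to show that $|V|=1$, so suppose $|V|\geq 2$.

If $r=1$, then either $0$ is an interior point of the interval $Z$, or $0$ is an endpoint and $Z$ has length greater than $1$. In both cases $Z$ has an interior integer point, a contradiction.

Let $r\geq 2$. By minimality, (\ref{eq-rank}) is strict for all non-empty proper $B\subset V$. So by \cite{edmonds}, $\alpha$ is an interior point, relative to the hyperplane $|\beta|=r$ in $\mathbb{R}^V$, of the convex hull of the vectors $1_I$ for the bases $I\su V$. For a divisorial valuation $\nu$ on $D$, consider the affine function
$$A(\beta)=a_\nu(\Omega)-\sum_{v\in V}\beta(v)\nu(\ell_v)$$
on this hyperplane. We have $A(\alpha)=a_\nu(\omega_D)$. We also have $A(1_I)\geq 0$ for every basis $I$, since $\Omega/\prod_{v\in I}\ell_v$ is the residue of $\omega_I$.

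If $A(\alpha)=0$, then $A$ vanishes identically. Hence $\nu(\ell_v)=\nu(\ell_{v_0})=0$ for all $v$, and $a_\nu(\Omega)=0$. But then the affine coordinates are regular at $\nu$, so $\Omega$ is regular there and $a_\nu(\Omega)\geq 1$. This contradiction shows that $a_\nu(\omega_D)>0$ for all $\nu$. As $\dim D\geq 1$, (H2) gives $\omega_D^\sharp=0$. On the other hand, Lemma \ref{lem-top} and (H1) give $\omega_D^\sharp=\omega_D\neq 0$. So $|V|=1$.

We return to the original weighting, and let $\alpha(e)=1$. By induction on $r$, it suffices to show that the image of the remaining weight in $\Q^r/\Q e$ is zero-sum free. Given a zero-sum of the image, distribute its coefficients over the preimages in proportion to $\alpha$. This gives a set $B\not\ni e$, numbers $0<t(v)<\alpha(v)$ and integers $c(v)$ with $\sum_{v\in B}(t(v)-c(v))v=\lambda e$ for some real $\lambda$. If $\lambda=0$, we have a zero-sum of $\alpha$. Otherwise, replacing $t$ by $t+\eta(t-c)$ for a small $\eta$, we may assume $\lambda\notin\Z$. Adding $e$ with coefficient $\lceil\lambda\rceil-\lambda$ then gives a zero-sum of $\alpha$.
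\end{proof}

\begin{lem}\label{lem-fixed}
Let $V\su\Q^r$ be finite. The zero-sum free weightings supported in $V$ form a compact set. There is a constant $C(V)$ such that for each of them there are linear forms $y_1,\dots,y_r$ whose levels all have weight at least $1-C(V)(r-|\alpha|)$.
\end{lem}

\begin{proof}
These weightings lie in $[0,1]^V$ by (\ref{eq-rank}). There are only finitely many possibilities for the set $B$ and the point $\sum t(v)v$ of a zero-sum, and each possibility occurs for the $\alpha$ in an open rational polyhedron. So the zero-sum free weightings form a finite union of rational polytopes.

In each polytope, the points with $|\alpha|=r$ form a (possibly empty) face. The rational points of this face satisfy the conclusion of Lemma \ref{lem-rational}. So do all its points, since there are only finitely many ways to assign $V$ to levels. The vertices outside the face have weight at most $r-c$ for some $c>0$. Thus, when $\alpha$ is written as a convex combination of vertices, those in the face have total coefficient at least $1-(r-|\alpha|)/c$. The lemma follows.
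\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Linear forms whose levels are all non-empty are linearly independent, so one direction follows from Lemma \ref{lem-fixed}. Conversely, suppose that every level has weight $1$, and let $j$ be the highest level meeting $B$. Then the $j$-th coordinate of $\sum t(v)v$ lies strictly between $0$ and $1$, whereas it is an integer on $\langle B\rangle$.
\end{proof}

We need two more lemmas. The first is a non-vanishing statement of the kind usually derived from Nadel's vanishing theorem.

\begin{lem}\label{lem-cover}
Let $\alpha$ be a weighting of $\Q^r$ with support $V$, such that $\alpha(V\setminus W)>\operatorname{codim}W$ for every proper subspace $W$. Then for every $b\in\mathbb{R}^r$ there are numbers $0<t(v)<\alpha(v)$ with $b+\sum_{v\in V}t(v)v\in\langle V\rangle$.
\end{lem}

\begin{proof}
The hypothesis also holds for some $\alpha'\leq(1-2\eta)\alpha$ with rational values, where $\eta>0$. By \cite{edmonds}, the largest weight of a $\beta\leq\alpha'$ satisfying (\ref{eq-rank}) is $\min_{B\su V}(\rk B+\alpha'(V\setminus B))=r$. Take such a $\beta$ with rational values, identify the group generated by its support with $\Z^r$, and let $Z$ be its zonotope.

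For rational $b$, apply the construction above to $\beta$. By (H3), $\omega_D$ is the residue of a log form on $Y$. Projecting to an eigenspace, we may assume that this form is $h\omega$, and then $h\neq 0$. So $b+Z$ contains an integer point by Lemma \ref{lem-forms}. As $Z$ is compact, the same holds for all real $b$. Now apply this to $b+\eta\sum_v\alpha(v)v$.
\end{proof}

By the \emph{bounded case} of Theorem \ref{thm1} we mean the statement, for all $r$ and $m$, for sequences with at most $m$ distinct terms, with $C$ allowed to depend on $m$ as well.

\begin{lem}\label{lem-uniform}
Assume the bounded case of Theorem \ref{thm1}. Let $\alpha$ be a zero-sum free weighting of $\Q^r$ that has weight $\theta$ outside a set $V_0$ of at most $m$ vectors. Then there are linear forms $y_1,\dots,y_r$ whose levels all have weight at least $1-\theta-C(r,m)(r-|\alpha|)$.
\end{lem}

\begin{proof}
We may assume that the support lies in $\Z^r$. First let $\theta=0$. Apply the bounded case to the sequences in Lemma \ref{lem-modp}. For infinitely many $p$, the vectors are assigned to the levels in the same way. The linear equations on $y_1,\dots,y_r$ that express this assignment are solvable modulo infinitely many primes, and hence over $\Q$. Letting $p\to\infty$ gives the claim.

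In general, let $\alpha_0$ be the restriction of $\alpha$ to $V_0$, and let $P$ be the set of integer points in the convex hull of the support of $\alpha$. Among the weightings $\beta$ on $P$ with $|\beta|=\theta$ for which $\alpha_0+\beta$ is zero-sum free, choose one that minimizes $\sum_v\beta(v)\|v\|_2^2$. It suffices to show that $\beta$ has at most $2c_r$ vectors in its support, since we can then apply the first case to $\alpha_0+\beta$.

Otherwise, apply (\ref{eq-ad}) for a large prime $p$ to $p-1$ copies of each of these vectors. This gives a point $w\in P$ that is a convex combination $\sum_{v\in B}\lambda(v)v$ with positive coefficients, where $B$ lies in the support of $\beta$ and $|B|\geq 2$. As $p$ is large, $w\in\langle B\rangle$. For small $\eta>0$, the weighting $\beta'=\beta-\eta\lambda+\eta1_w$ has smaller $\sum_v\beta'(v)\|v\|_2^2$. In a zero-sum of $\alpha_0+\beta'$ using $w$, we could rewrite the share of $t(w)w$ proportional to the new weight $\eta$ by means of $w=\sum\lambda(v)v$. Since $w\in\langle B\rangle$, this would give a zero-sum of $\alpha_0+\beta$. A zero-sum not using $w$ is already one of $\alpha_0+\beta$. So $\alpha_0+\beta'$ is zero-sum free, a contradiction.
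\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sect3}

We prove Theorem \ref{thm1} first in the bounded case and then in general. The two proofs are the same, except that in two places the second uses Lemma \ref{lem-uniform} where the first uses Lemma \ref{lem-fixed}. So we give them together. The plan is to obtain the structure with error $o(n)$, and then to show that any error $k$ with $\Delta+1\ll k\ll n$ can be improved to $o(k)$.

Suppose that the theorem fails for some $r$. Take counterexamples with exactly $rn-\Delta$ terms for $C=1,2,\dots$ and form their ultraproduct (see \cite{goldblatt} for the terminology). We obtain a ring $R=\Z_n$ and an internal zero-sum free sequence $S$ in $G=R^r$ with $rn-\Delta$ terms. Let $k$ be minimal such that some coordinate system has at least $n-k$ terms in every level. Then
$$\Delta+1\ll k\leq n.$$
Here $a\ll b$ and $a=o(b)$ mean that $a/b$ is infinitesimal, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ are standard. ``Finite'' means of standard cardinality, $m$ always denotes a standard positive integer, and $\eps$ a standard positive real. Subgroups, homomorphisms, random variables and sets of terms are internal, unless they are defined by external conditions. Overspill is the fact that an internal property of all standard integers holds for some unlimited integer.

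An element $w$ is \emph{torsion} if $mw=0$ for some $m$. An element $w\in R$ is \emph{rational} if some $mw$ is a standard integer, and \emph{irrational} otherwise. Modulo torsion, the rational elements form a subgroup of $\Q$. Let $\|w\|$ be the least absolute value of a representative of $w\in R$. Each $m$ kills only finitely many elements, and non-zero torsion elements have $\|w\|=\Omega(n)$.

We regard the terms of $S$ as distinct objects, and write $x_i(X)$ for the $i$-th coordinate of the sum of a set $X$ of terms. A \emph{scale} is an unlimited number $\kappa\leq n$. A random element of $R$ is \emph{spread at scale $\kappa$} if, for some $\eps$, each interval of length $\eps\kappa$ has probability at most $1/(2r)$. This property is preserved by adding an independent random element and by decreasing $\kappa$.

\begin{lem}\label{lem-spread}
Let $d_1,\dots,d_L\in R$ be non-torsion, where $L=\Omega(\kappa)$. For every $m$ there is a random set $I$ of indices, of size always divisible by $m$, such that $\sum_{l\in I}d_l$ is spread at scale $\kappa$. If $\kappa\ll n$ and all $d_l$ are irrational, then the sum can be made spread at a scale $\kappa'\gg\kappa$.
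\end{lem}

\begin{proof}
Call a number \emph{small} if it is $o(\kappa)$ for the first statement, and if it is $O(\kappa)$ for the second. Set $m$ indices aside and let $M=2rm$. Choose $M$ sets of remaining indices such that the minimum distance between their sums is as large as possible. If this distance is not small, take $2r$ of the sets whose sizes are congruent modulo $m$, pad them with the same spare indices, and choose one uniformly.

Otherwise all subset sums lie in $M$ intervals of small length. One interval contains $\Omega(\kappa)$ of the $d_l$, and we keep only these. Two of the sums of the first $0,1,\dots,M$ of them lie in the same interval. Hence there is an $a$ with $1\leq a\leq M$ such that all $ad_l$ are represented by small integers. These integers are non-zero, and for the second statement they are unlimited. At least half of them have the same sign. Their partial sums travel in small steps through a distance that is not small, yet they lie in $M$ intervals of small length. This is impossible.
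\end{proof}

Given a coordinate system, we say that $x_i$ is \emph{wild} on a set of terms if the set contains $\Omega(\kappa)$ disjoint pairs on which the difference of $x_i$ is irrational. A \emph{type} at scale $\kappa$ is a set of $\Omega(\kappa)$ terms on which every coordinate is constant or wild.

\begin{lem}\label{lem-types}
For every $\eps$, every set of terms can be partitioned into finitely many types and at most $\eps\kappa$ further terms.
\end{lem}

\begin{proof}
We use induction on the number of non-constant coordinates. If the set has more than $\eps\kappa$ terms and is not a type, then some $x_i$ is neither constant nor wild. Let $F_m$ be the finite set of solutions of the equations $aw=b$ with $1\leq a\leq m$ and $|b|\leq m$. By overspill, for some $m$ a maximal family of disjoint pairs with difference outside $F_m$ has fewer than $\eps\kappa/4$ pairs. On the other terms, $x_i$ takes finitely many values. Apply the induction hypothesis, with a smaller $\eps$, to each value.
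\end{proof}

If $x_i$ is constant on each type in a finite family $T$, we put $x_i(u)=\sum_{\tau\in T}u_\tau x_{i,\tau}$ for an integer vector $u$, where $x_{i,\tau}$ is the value of $x_i$ on $\tau$.

\begin{lem}\label{lem-realize}
Let $T$ be a non-empty finite family of disjoint types at scale $\kappa$, and let $N$ be a standard subgroup of $\Z^T$. Let $a$ be a hyperinteger vector and $b$ a hyperreal vector such that $b-a$ is in the linear span of $N$, and such that $b_\tau=\Omega(\kappa)$ and $|\tau|-b_\tau=\Omega(\kappa)$ for all $\tau$. For every $m$ there is a random non-empty set $X\su\bigcup T$ with $|X\cap\tau|=b_\tau+O(\kappa)$ and $|X\cap\tau|\equiv a_\tau\pmod m$, such that for each $i$ the following hold.
\begin{itemize}
\item[(i)] If $x_i$ is constant on all types and $x_i(u)$ is torsion for all $u\in N$, then $x_i(X)=x_i(a)$.
\item[(ii)] Otherwise, $x_i(X)$ is spread at scale $\kappa$.
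\item[(iii)] If $\kappa\ll n$, and $x_i$ is wild on some type or $x_i(u)$ is irrational for some $u\in N$, then $x_i(X)$ is spread at a scale $\kappa'\gg\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
Replace $m$ by a multiple that kills the torsion elements in (i). Round $b$ to a vector $c=b+O(1)$ such that $c-a$ is a hyperinteger combination of vectors in $mN$. For each $i$ not covered by (i), make an independent random choice by Lemma \ref{lem-spread}, with $L=\lfloor\eps\kappa\rfloor$, as follows. If $x_i$ is wild on a type, reserve $L$ of the corresponding pairs, disjoint from all other reserved pairs, and put one term of each pair into $X$, as determined by $I$. Otherwise take $u\in mN$ with $x_i(u)$ non-torsion, and irrational if possible. Put $d_l=x_i(u)$ for all $l$, and add $|I|u$ to $c$.

Finally, add an initial segment of the unreserved terms of each $\tau$ so that $|X\cap\tau|=c_\tau$. This is possible if $\eps$ is small. Then (i) holds, and in the other cases $x_i(X)$ has an independent summand that is spread as required.
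\end{proof}

We next introduce a form of the level structure that allows torsion errors. Consider a coordinate system, disjoint sets of terms $L_1,\dots,L_h$, and sets $V_j\su\{1,\dots,j-1\}$. The \emph{defect} of $g\in L_j$ is the vector $(x_i(g)-\delta_{ij})_{i\notin V_j}$, where $i$ ranges up to $r$. The defect of a subset of $L_j$ is the sum of the defects of its terms. We consider the following conditions, for all $j\leq h$.
\begin{itemize}
\item[(S1)] $|L_j|\geq n-o(\kappa)$, and for every $\eps$ some $m$ kills the defects of all but $\eps\kappa$ terms of $L_j$.
\item[(S2)] $\Omega(\kappa)$ terms of $L_j$ have defect zero.
\item[(S3)] For each $i\in V_j$, there are $\Omega(\kappa)$ disjoint pairs in $L_j$ on which the difference of $x_i$ is non-torsion.
\end{itemize}
If (S1) and (S2) hold, we speak of a \emph{staircase} of height $h$ at scale $\kappa$. It is \emph{normalized} if (S3) holds as well.

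\begin{lem}\label{lem-normal}
Every staircase can be normalized by changing the sets $V_j$ and adding to each $x_i$ with $i<h$ a combination of $x_{i+1},\dots,x_h$.
\end{lem}

\begin{proof}
Start with $V_j=\{1,\dots,j-1\}$, and treat $j=1,\dots,h$ in turn. Suppose that (S3) fails for $i\in V_j$. As in Lemma \ref{lem-types}, for every $\eps$ some $mx_i$ is then constant on all but $\eps\kappa$ terms of $L_j$. So $x_i$ takes some value $c$ on $\Omega(\kappa)$ terms of defect zero. Replace $x_i$ by $x_i-cx_j$ and remove $i$ from $V_j$. Then (S1) and (S2) still hold for $L_j$. For $l>j$ the defects in $L_l$ do not change. For $l<j$ the coordinate $x_j$ is part of the defect, so (S1), (S2) and (S3) are preserved.
\end{proof}

A set $J\su\{1,\dots,h\}$ is \emph{closed} if $V_j\su J$ for all $j\in J$. Its \emph{sources} are the elements of $J\setminus\bigcup_{j\in J}V_j$.

\begin{lem}\label{lem-complete}
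Consider a normalized staircase at scale $\kappa$ and a non-empty closed set $J$. Let $Y$ be a random element of $G$ with $x_i(Y)=0$ for all $i\notin J$. Suppose that for each source $i$, either $x_i(Y)$ is spread at scale $\kappa$, or always $\|x_i(Y)\|=\Omega(\kappa)$. Then, for some outcome, $-Y$ is the sum of a non-empty subset of $\bigcup_{j\in J}L_j$.
\end{lem}

\begin{proof}
We construct random sets $X_j\su L_j$ of defect zero, for $j\in J$ in decreasing order. Let $Y_j$ be $Y$ plus the sum of all $X_l$ with $l>j$. Assume for the moment that, for some $\eps$,
\begin{equation}\label{eq-far}
\mathbb{P}\big(\|x_j(Y_j)\|<\eps\kappa\big)\leq 1/(2r).
\end{equation}

For each $i\in V_j$, reserve $\Omega(\kappa)$ pairs from (S3). We can arrange that the first members have a common defect, that the second members have a common defect, and that both are killed by an $m$ dividing the number of pairs. By Lemma \ref{lem-spread}, we can choose one term from each pair at random so that the resulting set $W_{j,i}$ has defect zero and $x_i(W_{j,i})$ is spread. We do this independently of all earlier choices. We take all reserved pairs to be disjoint and to use at most $\eps\kappa/4$ terms, including at most half of the terms of defect zero.

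Among the unreserved terms of $L_j$ there are subsets of defect zero of every size up to $n-\eps\kappa$. Indeed, some $m'$ kills all but $\eps\kappa/4$ of the defects, so we can use blocks of $m'$ terms with equal defect together with fewer than $m'$ terms of defect zero. If $\|x_j(Y_j)\|\geq\eps\kappa$, let $X_j$ be the union of the sets $W_{j,i}$ and such a subset, depending only on $Y_j$, with $|X_j|\equiv-x_j(Y_j)\pmod n$. Otherwise let $X_j$ be the union of the sets $W_{j,i}$.

It remains to check (\ref{eq-far}). If $j$ is a source, then $x_j(Y_j)=x_j(Y)$. Otherwise, let $l\in J$ be minimal with $j\in V_l$. Then $x_j(Y_j)=x_j(Y_l)+x_j(X_l)$ has the independent spread summand $x_j(W_{l,j})$. So (\ref{eq-far}) holds.

With probability at least $1/2$, we have $\|x_j(Y_j)\|\geq\eps\kappa$ at every step. Then $X_j$ is non-empty and cancels the $j$-th coordinate, and later steps do not change this coordinate. The coordinates outside $J$ are zero throughout.
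\end{proof}

\begin{remark}\label{rem-complete}
Given a normalized staircase, there is no random non-empty set $X$ of terms outside it such that $x_i(X)=0$ for $i>h$, and each other $x_i(X)$ is a fixed torsion element or is spread at scale $\kappa$. Indeed, let $J$ be the smallest closed set containing all $i$ for which $x_i(X)$ is not identically zero. If $J$ is empty, then $X$ sums to zero. Otherwise Lemma \ref{lem-complete} completes $X$ to a zero-sum subsequence.
\end{remark}

\begin{lem}\label{lem-exact}
If there is a staircase of height $r$ at scale $\kappa$, then $k=o(\kappa)$.
\end{lem}

\begin{proof}
Normalize the staircase. Draw an edge $j\to i$, possibly a loop, if $x_i(g)\neq\delta_{ij}$ for $\Omega(\kappa)$ terms $g\in L_j$. If there is no directed cycle, reorder the coordinates so that all edges go downwards. Then every level contains $n-o(\kappa)$ terms, as desired.

Otherwise let $K$ be a shortest directed cycle. For each of its edges $j\to i$ with $i\notin V_j$, choose $g_j\in L_j$ with torsion defect such that $x_i(g_j)\neq\delta_{ij}$, and such that $x_l(g_j)=\delta_{lj}$ whenever there is no edge $j\to l$. Remove these terms from the staircase and let $Y$ be their sum. Let $J$ be the smallest closed set containing $K$ and all $i$ with $x_i(Y)\neq 0$.

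Let $i$ be a source of $J$. If $i\notin K$, then $x_i(Y)$ is a non-zero torsion element. If $i\in K$, then its predecessor is the only vertex of $K$ with an edge to $i$, so $x_i(Y)$ or $x_i(Y)-1$ is a non-zero torsion element. In both cases $\|x_i(Y)\|=\Omega(n)$. So Lemma \ref{lem-complete} gives a zero-sum subsequence, a contradiction.
\end{proof}

We now construct a staircase of height $r$ at scale $n$. The \emph{mass} of a set $A$ of terms is the standard part of $|A|/n$. It extends to a countably additive measure, the Loeb measure, to which ``almost all'' refers. A \emph{character} is a homomorphism to $R$.

\begin{lem}\label{lem-order}
A set of terms of mass greater than $s-1$, where $1\leq s\leq r$, generates a subgroup of order $\Omega(n^s)$.
\end{lem}

\begin{proof}
Suppose that the subgroup $H$ has order $o(n^s)$. Then its $s$-th largest invariant factor $q$ (possibly $1$) is $o(n)$. The group $qH$ embeds in $\Z_{n/q}^{s-1}$, and $H/qH$ embeds in $\Z_q^r$. By (\ref{eq-ad}), all but $c_rq$ of the terms can be split into blocks of size $q$ with sums in $qH$. These sums form a zero-sum free sequence. So by (\ref{eq-girard}) there are at most $(s-1+o(1))n$ terms.
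\end{proof}

Call a set $A$ of terms \emph{$s$-tight} if it has mass $s$ and, for every $\eps$, all but $\eps n$ of its terms lie in a subgroup $H_\eps$ of order $O(n^s)$. The whole sequence $S$ is $r$-tight.

\begin{lem}\label{lem-quotient}
Let $A$ be $s$-tight, where $s\geq 1$. Then there are $j\geq 1$ and a homomorphism $\chi\colon G\to R^j$ such that $\chi(g)$ has rational coordinates for almost all $g\in A$, the values in $\Q^j$ of positive mass span $\Q^j$, and $\chi(g)$ is torsion outside a subset of $A$ of mass at most $j$.
\end{lem}

\begin{proof}
\emph{Step 1: large sets of subset sums.} Fix a small $\eps$ and discard the terms outside $H_\eps$. By Lemma \ref{lem-order}, the subgroups generated by at least $(s-1/2)n$ of the remaining terms have bounded index in $H_\eps$. Take a small standard $\eta\in(0,\eps)$, and discard up to $\eta n$ terms as long as this shrinks the generated subgroup. The number of rounds is bounded independently of $\eta$, so we may assume that we lose at most $\eps n$ terms. What is left generates a subgroup $G'$, and still does so after the removal of any $\eta n$ terms.

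Let $\mathcal B(\rho)$ be the ball of radius $\rho$ for any symmetric generating set of $G'$. We claim that there is a standard $C$ with
\begin{equation}\label{eq-ball}
|\mathcal B(\rho)|\geq\Big(\frac{\rho}{Cn}\Big)^C|G'|\qquad\text{for all integers }0\leq\rho\leq n.
\end{equation}
Since $|G'|\leq n^r$, there is a $\rho_0\leq\sqrt n$ with $|\mathcal B(5\rho_0)|\leq 5^{3r}|\mathcal B(\rho_0)|$. By Ruzsa's covering lemma \cite{taovu}, $\mathcal B(4\rho_0)\su Q+\mathcal B(2\rho_0)$ for some $Q\su\mathcal B(4\rho_0)$ with $|Q|\leq 5^{3r}$. A shortest word for an element is zero-sum free, so $G'$ has diameter $O(n)$ by (\ref{eq-ad}). Iterating the covering gives
$$G'=\mathcal B(2\rho_0)+\sum_{g\in Q}\{0,1,\dots,O(n/\rho_0)\}\cdot g.$$
So for $\rho\geq 8|Q|\rho_0$ the group $G'$ is covered by $O(n/\rho)^{|Q|}$ translates of $\mathcal B(\rho)$. For smaller $\rho$, (\ref{eq-ball}) is trivial when $C$ is large.

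Now let $K$ be a large standard number, and select terms greedily. Let $Y$ be the set of subset sums of the selected terms, including $0$, and let $\delta=|Y|/|G'|$. Let $\theta$ be the maximum of $|(Y+g)\setminus Y|/|Y|$ over the unselected terms $g$. As long as $\theta>K/n$, select a term attaining the maximum.

Consider the balls defined by the unselected terms and their negatives. If $\rho\theta\leq 1/2$, then every $w\in\mathcal B(\rho)$ satisfies $|Y\cap(Y+w)|\geq|Y|/2$, and so $|\mathcal B(\rho)|\leq 2|Y|$. Hence (\ref{eq-ball}) gives
$$1/\theta\leq\min\big(n/K,\ O(n\delta^{1/C}+1)\big)$$
at each of the first $\eta n$ steps. Summing over the $O(\log n)$ dyadic ranges of $\delta$, we see that the process stops after $O(n(\log K)/K)<\eta n/6$ steps. At that point $\delta=\Omega(1)$, by (\ref{eq-ball}) with $\rho=\lfloor n/(2K)\rfloor$. Running the process three times on disjoint terms gives sets $Y_1,Y_2,Y_3$ of density at least some standard $\delta>0$.

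\emph{Step 2: bounded characters.} Let $f$ be the normalized convolution of the indicator functions of $Y_1,Y_2,Y_3$ on $G'$, and choose $g_0$ with $f(g_0)\geq\delta^3$. Let $\Gamma$ be the set of characters of $G'$ at which the normalized Fourier coefficient of $Y_1$ has absolute value at least $\delta^3/4$. By Parseval's identity, $\Gamma$ is finite. By Fourier inversion and Cauchy-Schwarz, if $\|\gamma(w)\|=o(n)$ for all $\gamma\in\Gamma$, then $|f(g_0-w)-f(g_0)|\leq\delta^3/2+o(1)$. Thus
\begin{equation}\label{eq-bohr}
g_0-w\in Y_1+Y_2+Y_3\qquad\text{whenever }\|\gamma(w)\|=o(n)\text{ for all }\gamma\in\Gamma.
\end{equation}

An unselected term $g$ satisfies $|(Y_1+g)\setminus Y_1|\leq K|Y_1|/n$. Comparing Fourier coefficients gives $\|\gamma(g)\|=O(1)$ for all $\gamma\in\Gamma$. So $(\gamma(g))_{\gamma\in\Gamma}$ is represented by one of finitely many vectors $v\in\Z^\Gamma$. Let $\alpha(v)$ be the mass of the unselected terms with vector $v$, and discard the terms with $\alpha(v)=0$. The remaining terms have mass at least $s-3\eps$ and generate $G'$. Hence $(\gamma(g_0))_{\gamma\in\Gamma}$ is represented by $nb+o(n)$ for some standard $b$ in the real span of the support of $\alpha$.

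Suppose that Lemma \ref{lem-cover} applies to $\alpha$ within the span of its support. Take $\lfloor t(v)n\rfloor$ terms with each vector $v$, and let $\sigma$ be their sum. Then (\ref{eq-bohr}) applies to $w=g_0+\sigma$. So $-\sigma\in Y_1+Y_2+Y_3$, and we have a zero-sum subsequence.

Therefore the hypothesis of Lemma \ref{lem-cover} fails for a subspace of some codimension $j\geq 1$. Take integer combinations of the characters in $\Gamma$ that define this subspace, and extend them to $G$. We obtain $j$ characters which, on a subset of $A$ of mass at least $s-3\eps$, have bounded integer values, are linearly independent modulo null sets, and vanish outside a set of mass at most $j$.

\emph{Step 3: letting $\eps\to 0$.} Take the group of characters of $G$ modulo those that are torsion on almost all of $A$, and tensor it with $\Q$. Let $\mathcal C_\eps$ be the subspace spanned by the characters that have bounded integer values on $A$ outside a set of mass at most $3\eps$.

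We claim that $\dim\mathcal C_\eps\leq s$ for small $\eps$. Any $s+1$ such characters are bounded on a common set $B\su A\cap H_\eps$ of mass greater than $s-1$. If they were linearly independent as integer-valued functions on $B$, they would map $H_\eps$ onto a group of order $\Omega(n^{s+1})$. So a non-trivial standard combination vanishes on $B$. By Lemma \ref{lem-order}, it vanishes on a subgroup of finite index in $H_{\eps'}$ for every small $\eps'$. Hence it is torsion on almost all of $A$, which proves the claim.

The spaces $\mathcal C_\eps$ shrink with $\eps$, so they are all equal to one space $\mathcal C$ for small $\eps$. The characters in $\mathcal C$ are rational on almost all of $A$. They give a measure $\mu$ of mass $s$ on the countable dual space $\mathcal C^*$. By Step 2, there is a subspace $W_\eps\su\mathcal C^*$ of codimension $j\geq 1$ whose complement has measure at most $j+3\eps$. Pass to a sequence $\eps\to 0$ along which $j$ is constant and each point of $\mathcal C^*$ is eventually in $W_\eps$ or eventually outside it. The points of the first kind span a subspace of codimension at least $j$. The others have measure at most $j$, by Fatou's lemma. Let $\chi$ consist of $j$ characters that are linearly independent in $\mathcal C$ and vanish on this subspace.
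\end{proof}

\begin{lem}\label{lem-staircase}
Every $s$-tight set $A$ contains a staircase of height $s$ at scale $n$.
\end{lem}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Take $\chi$ and $j$ from Lemma \ref{lem-quotient} and put $h=s-j$. Let $A_0\su A$ agree, up to a null set, with the set where $\chi$ is torsion. For small $\eps$ and every $m$, the group $m\chi(H_\eps)$ has order $\Omega(n^j)$, so $H_\eps\cap\ker(m\chi)$ has order $O(n^h)$. Hence $A_0$ has mass at most $h$ by Lemma \ref{lem-order}, and it is $h$-tight. So it contains a staircase of height $h$.

Put $\pi=(x_{h+1},\dots,x_r)$. For a suitable $m$, both $m\chi$ and $m\pi$ vanish on all but $\eps n$ terms of $A_0$. By Lemma \ref{lem-order}, $\pi$ is therefore torsion on $H_\eps\cap\ker\chi$ (if $h=0$, this group is finite). Almost every term lies in $H_\eps$ for all small $\eps$ of the form $2^{-i}$. So, outside a null set, every linear relation between the values of $\chi$ in $\Q^j$ also holds between the values of $\pi$ in $R^{r-h}\otimes\Q$. We are thus in the following situation.
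\begin{itemize}
\item[($*$)] The set $A$ contains a staircase of height $h$ and a disjoint set $A'$ of mass $j=s-h$. Almost all values of $\pi$ on $A'$ lie in a subspace of $R^{r-h}\otimes\Q$ of dimension at most $j$.
\end{itemize}
It suffices to show that if ($*$) holds with $j\geq 1$, then it holds for $h+1$ and $j-1$. Normalize the staircase, embed the subspace in $\Q^j$, and let $\mu$ be the distribution of $\pi$ on $A'$.

We claim that the restriction of $\mu$ to any finite set is zero-sum free. Suppose that $t$ is a zero-sum. For each $v$ that it uses, take finitely many disjoint types in $A'$ at scale $n$, of total mass greater than $t(v)$, on each of which $\pi$ is constant with image $v$. Distribute $t(v)$ over them in proportion to their masses. We obtain numbers $t_\tau$, vectors $v_\tau$ and integers $c_\tau$ with $\sum t_\tau v_\tau=\sum c_\tau v_\tau$. Apply Lemma \ref{lem-realize} with $a=nc$, $b=nt$, and $N$ the group of integer relations between the $v_\tau$. Then $\pi(X)=0$, and each other coordinate of $X$ is zero or spread. This contradicts Remark \ref{rem-complete}.

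It follows that $\mu$ has an atom of mass $1$. In the bounded case $\mu$ has finite support, and we apply Lemma \ref{lem-fixed}. In general, fix a finite set $V_0$ of measure at least $j-\eps$, and apply Lemma \ref{lem-uniform} to larger and larger finite sets. The first level is a single point, so there is an atom of mass at least $1-2\eps$. This holds for every $\eps$.

Let $L\su A'$ agree with the preimage of the atom up to a null set. Let $e\in R^{r-h}$ be a value of $\pi$ of positive mass on $L$, and let its order be $n/d$. By Lemma \ref{lem-order}, applied to most of $L$ and of the staircase, $d$ is standard.

Suppose that $d\geq 2$. Take disjoint types in $L$ of total mass greater than $1/2$, on each of which $\pi-e$ is a constant torsion element, with $\pi=e$ on one of them, $\tau_0$. Apply Lemma \ref{lem-realize} with $N=\{u\mid\sum u_\tau=0\}$, with $a=(n/d)1_{\tau_0}$, and with $b$ proportional to the sizes of the types. Then $\pi(X)=(n/d)e=0$, and each other coordinate of $X$ is spread or a fixed element killed by $d$. This again contradicts Remark \ref{rem-complete}.

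So $e$ has order $n$, and we can change $x_{h+1},\dots,x_r$ linearly so that $e=(1,0,\dots,0)$. Then $L_{h+1}=L$ extends the staircase, with $V_{h+1}=\{1,\dots,h\}$. The new projection $\pi$ kills $e$, so ($*$) holds for $A'\setminus L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Lemmas \ref{lem-staircase} and \ref{lem-exact} give $k\ll n$. We will construct a staircase of height $r$ at scale $k$. By Lemma \ref{lem-exact}, this yields the contradiction $k=o(k)$.

Fix a coordinate system with at least $n-k$ terms in each level, and let $L_j$ consist of the terms in level $j$. Run the procedure of Lemma \ref{lem-normal} in the following form. If $L_j$ does not contain $\gg k$ disjoint pairs on which the difference of $x_i$ is non-torsion, then by overspill some $mx_i$ is constant on all but $O(k)$ terms. Remove these terms from $L_j$, subtract the appropriate multiple of $x_j$ from $x_i$, and remove $i$ from $V_j$. In the end $|L_j|\geq n-O(k)$, all defects are killed by one $m$, and we have a normalized staircase at every scale $\kappa$ with $k\ll\kappa\leq\kappa_0$, for some $\kappa_0\gg k$. We may assume that $m\mid n$.

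\emph{A rational model.} Fix a standard $\theta>0$. Choose finitely many disjoint types at scale $k$ that cover all but $\theta k$ terms of $S$. Then take $\eps$ small, and add further types so that all but $\eps k$ terms are covered. We arrange that each type either is disjoint from all $L_j$, or lies in one $L_j$ and has constant defect. In the bounded case we use one family of types, each consisting of equal terms, for all $\theta$ and $\eps$. Split every type with a wild coordinate into two types that are wild in the same coordinates.

Choose a $\Q$-linear map $\psi\colon R\otimes\Q\to\Q$ with $\psi(1)=1$ that is injective on the finitely many classes of $0$, $1$ and the constant values of coordinates on types. For each type $\tau$ define $v_\tau\in\Q^r$ as follows. If $x_i$ is constant on $\tau$, then the $i$-th entry is $\psi$ of this constant. If $x_i$ is wild, then the entry is $2$ for one half of the split type and $3$ for the other half. Put
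$$\alpha=\sum_\tau\frac{|\tau|-\eps'k}{n}\,1_{v_\tau},$$
where $\eps'>0$ is standard and so small that all summands are positive and $|\alpha|\geq r-2\eps k/n$. Here we use $\Delta\ll k$. This is a weighting with standard finite support and hyperreal values. The results of Section \ref{sect2} apply to it by transfer.

\emph{The model is zero-sum free.} Suppose that it has a zero-sum. Distributing the coefficients gives a family $T$ of types and numbers $0<t_\tau<(|\tau|-\eps'k)/n$ for $\tau\in T$. The lattice point $\sum t_\tau v_\tau$ is bounded, so it equals $\sum c_\tau v_\tau$ with standard integers $c_\tau$. By transfer, it also equals $\sum t^*_\tau v_\tau$ with standard positive reals $t^*_\tau$. Put $b=(n-\eta k)t+\eta kt^*$ for a small standard $\eta>0$. Then $b_\tau$ and $|\tau|-b_\tau$ are $\Omega(k)$.

Apply Lemma \ref{lem-realize} at scale $k$, with $a=nc$ and $N$ the group of integer relations between the $v_\tau$ for $\tau\in T$. If $x_i$ is constant on all these types and $u\in N$, then $\psi(x_i(u))=0$, so $x_i(u)$ is torsion or irrational. Hence there is a $\kappa$ with $k\ll\kappa\leq\kappa_0$ such that each $x_i(X)$ is zero or spread at scale $\kappa$. All numbers $|X\cap\tau|$ are divisible by $m$, so each $X\cap L_j$ has defect zero.

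Let $J$ be the smallest closed set containing the indices of the spread coordinates. It is non-empty, since $X$ does not sum to zero. Let $Y$ be the sum of $X\setminus\bigcup_{j\in J}L_j$. For $i\notin J$ we have $x_i(Y)=0$. For a source $i$ we have $x_i(Y)=x_i(X)-|X\cap L_i|$. This is spread at scale $\kappa$, because $|X\cap L_i|$ varies only by $O(k)$. So Lemma \ref{lem-complete} gives a zero-sum subsequence of $S$, a contradiction.

\emph{Returning to $S$.} In the bounded case, apply Lemma \ref{lem-fixed}. In general, apply Lemma \ref{lem-uniform}, with $V_0$ the set of vectors of the types chosen before $\eps$. In both cases the constant does not depend on $\eps$. So for small $\eps$ there are linear forms $y_1,\dots,y_r$ whose levels have weight at least $1-2\theta k/n$. They can be taken standard, as the support of $\alpha$ is standard.

We claim that their levels are those of a reordering of the usual coordinates on $\Q^r$, which we also denote by $x_1,\dots,x_r$. Call a type \emph{big} if it has $\gg k$ terms. All but $O(k)$ terms lie in big types, and each big type lies in some $L_j$. Since $|\alpha|\leq r$, the vector of each big type lies in a level of $y_1,\dots,y_r$, and each of these levels has weight at most $1+O(k/n)$.

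Write $y_r=\sum_l\lambda_lx_l$, and let $i$ be minimal with $\lambda_i\neq 0$. On the vectors of the big types in $L_i$ we have $y_r=\lambda_i$, so $\lambda_i=1$. These types have weight at least $1-O(k/n)$, so $y_r$ vanishes on the vectors of all other big types. Let $l>i$, and suppose we know that $\lambda_{i+1}=\dots=\lambda_{l-1}=0$. Then $x_i=-\lambda_l$ on the vectors of all big types in $L_l$. By the choice of the $v_\tau$, the coordinate $x_i$ is constant modulo torsion on all but $O(k)$ terms of $L_l$. Hence $i\notin V_l$, so $x_i$ is torsion on $L_l$ and $\lambda_l=0$. Thus $y_r=x_i$.

Now restrict to the hyperplane $x_i=0$ and repeat the argument with $y_{r-1}$ and the remaining indices, and so on. This proves the claim. It also shows that $i\notin V_l$ whenever $i$ comes after $l$ in the new order.

One order occurs for arbitrarily small $\theta$, and we renumber the coordinates accordingly. For every $\theta$ and $j$, some $m'$ kills $(x_j-1,x_{j+1},\dots,x_r)$ on at least $n-2\theta k$ terms. By overspill, we obtain disjoint sets that satisfy (S1) at scale $k$ with $V_j=\{1,\dots,j-1\}$, and that contain all terms on which this vector is zero. These include the terms of defect zero in the old staircase, so (S2) holds as well. This is the required staircase at scale $k$.
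\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sect4}

Let $q$ be a power of a prime $p$. We will use that for $0\leq i<q$ the value of $\binom{x}{i}$ modulo $p$ depends only on $x$ modulo $q$.

\begin{lem}\label{lem-poly}
Suppose that $q\mid n$ and $q>r\delta$, where $\delta\geq 0$ is an integer. For $j=1,\dots,r$, let $L_j$ be a sequence of $M=n-1-\delta$ elements of the $j$-th level of $\Z_n^r$. Then there is a function $f_r\colon\Z_n^r\to\F_p$ of degree at most $r\delta$ such that $f_r(0)=1$, and such that $-y$ is a (possibly empty) subsum of $L_1\cup\dots\cup L_r$ whenever $f_r(y)\neq 0$.
\end{lem}

\begin{proof}
We use induction on $r$, starting with $f_0=1$. Let $g'$ denote the first $r-1$ coordinates of $g$. Given $y$, let $N\in[0,n)$ and $N_0\in[0,q)$ be the residues of $-y_r$ modulo $n$ and modulo $q$. For $J\su L_r$ put
$$P(J)=f_{r-1}\Big(y'+\sum_{g\in J}g'\Big)=\sum_{I\su J}c_I,\qquad\text{where }\ c_I=\Big(\prod_{g\in I}\partial_{g'}\Big)f_{r-1}(y').$$
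As a function of $y'$, the coefficient $c_I$ has degree at most $(r-1)\delta-|I|$, and it vanishes if $|I|>(r-1)\delta$. Define
\begin{equation}\label{eq-f}
f_r(y)=(-1)^{N_0}\sum_{|J|=N_0}P(J)=(-1)^{N_0}\sum_I\binom{M-|I|}{N_0-|I|}c_I=\sum_I(-1)^{|I|}\binom{N_0+\delta}{\delta+|I|}c_I,
\end{equation}
where the last step uses $M\equiv-1-\delta\pmod q$. The last expression shows that $f_r$ has degree at most $r\delta$, that $f_r(0)=1$, and that $f_r(y)=0$ if $N_0\geq q-\delta$.

Suppose that $f_r(y)\neq 0$, so that $N_0\leq q-1-\delta$. By the induction hypothesis, it suffices to find a set $J$ with $|J|=N$ and $P(J)\neq 0$. If $N=n-q+N_0$, then for $i\leq(r-1)\delta$ we have
$$\binom{M-i}{N-i}=\binom{M-i}{q-1-\delta-N_0}\equiv\binom{q-1-\delta-i}{N_0-i}\equiv\binom{M-i}{N_0-i}\pmod p.$$
So $\sum_{|J|=N}P(J)=\pm f_r(y)\neq 0$.

Otherwise $N\leq M-q$. By (\ref{eq-f}), there is a set $J$ with $|J|=N_0$ and $P(J)\neq 0$. As long as $|J|<N$, choose a set $K\su L_r\setminus J$ of size $2q-1$. The binomial coefficient $\binom{2q-1-i}{q-1}$ is $1$ modulo $p$ for $i=0$, and $0$ modulo $p$ for $0<i<q$. Hence
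$$\sum_{K'\su K,\ |K'|=q}P(J\cup K')=P(J).$$
So we can add $q$ terms to $J$ while keeping $P(J)\neq 0$, and we eventually reach $|J|=N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\delta=\lceil C(r+d+1)\rceil$, with $C$ as in Theorem \ref{thm1}. Let $q$ be the largest prime power dividing $n$. It tends to infinity with $n$, so we may assume $q>r\delta$. By Theorem \ref{thm1}, the sequence $S$ contains $L_1,\dots,L_r$ as in Lemma \ref{lem-poly}, in suitable coordinates. The rest $E$ of $S$ has $r\delta-d$ terms. So
$$f(y)=\sum_{J\su E}(-1)^{|J|}f_r\Big(\sum_{g\in J}g-y\Big)$$
has degree at most $d$. If $f(y)\neq 0$, then $y$ is a possibly empty subsum of $S$. For $y=0$, all summands with $J\neq\emptyset$ vanish because $S$ is zero-sum free. Hence $f(0)=1$.
\end{proof}

\begin{remark}
For $d=-1$ the same argument gives both $f=0$ and $f(0)=1$. So for large $n$ there is no zero-sum free sequence with $r(n-1)+1$ terms, which is the theorem of Gao, Geroldinger, Wang and Zeng \cite{ggwz} mentioned in the introduction.
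\end{remark}

\end{document}
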